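\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3.1cm]{geometry}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\capdim}{capdim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\St}{St}
\def\Z{{\mathbb Z}}
\def\C{{\mathcal C}}
\def\EL{{\mathcal{EL}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{On the dimension of the ending lamination space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We lower the known bounds on the asymptotic dimension of the curve complex and the capacity dimension of the ending lamination space for punctured surfaces, and compute both in genus at most two. We also lower the bound on the covering dimension of the ending lamination space for all surfaces of genus at least three, and compute it in genus three.
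\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma=\Sigma_{g,p}$ be the orientable surface of genus $g$ with $p$ punctures. We assume throughout that $3g+p\geq 5$. Masur and Minsky \cite{MM} proved that the curve complex $\C(\Sigma)$ is hyperbolic, and Klarreich \cite{Kla} showed that its boundary is the space $\EL=\EL(\Sigma)$ of ending laminations. Three dimensions are attached to this pair of spaces: the covering dimension of $\EL$, the capacity dimension of $\EL$ in a visual metric, and the asymptotic dimension of $\C(\Sigma)$. They satisfy $\dim\EL\leq\capdim\EL$ and, by a theorem of Buyalo \cite{Bu}, $\asdim\C(\Sigma)\leq\capdim\EL+1$.

Bell and Fujiwara \cite{BF} proved that $\asdim\C(\Sigma)$ is finite. Gabai \cite{Ga} bounded $\dim\EL$ by $4g+p-4$ for $p>0$ and by $4g-5$ for $p=0$, and showed that the bound is attained in genus zero. Bestvina and Bromberg \cite{BB} proved that the same numbers bound $\capdim\EL$. The resulting bound on $\asdim\C(\Sigma)$ was reproved by Bestvina, Bromberg and Rasmussen \cite{BBR}, using a tower of maps whose fibers are quasi-trees. Hamenst\"adt \cite{Ham} improved Gabai's bound to $\dim\EL\leq\vcd\Mod(\Sigma)-1$. She left open whether this holds for the capacity dimension, and expressed the expectation that her bound is sharp.

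\begin{main}
If $g\leq 2$ then
$$\dim\EL=\capdim\EL=3g+p-4.$$
If $g\geq 3$ then
$$\capdim\EL\leq 4g+p-5\qquad\text{and}\qquad 3g+p-4\leq\dim\EL\leq 4g+p-7.$$
In particular $\dim\EL=3g+p-4$ whenever $g\leq 3$.
\end{main}

\begin{cor}\label{asdim}
We always have $\asdim\C(\Sigma)=\capdim\EL+1$. This number equals $3g+p-3$ if $g\leq 2$, and lies between $3g+p-3$ and $4g+p-4$ if $g\geq 3$.
\end{cor}

The table compares the upper bounds. A star marks an exact value.
\begin{center}
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{$\capdim\EL$} & \multicolumn{2}{c}{$\dim\EL$}\\
 & \cite{BB} & here & \cite{Ham} & here\\ \hline
$g=1,\ p\geq 3$ & $p$ & $(p-1)^*$ & $p-1$ & $(p-1)^*$\\
$g=2,\ p\geq 1$ & $p+4$ & $(p+2)^*$ & $p+3$ & $(p+2)^*$\\
$g=3,\ p\geq 1$ & $p+8$ & $p+7$ & $p+7$ & $(p+5)^*$\\
$g\geq 4,\ p\geq 1$ & $4g+p-4$ & $4g+p-5$ & $4g+p-5$ & $4g+p-7$\\
$g=3,\ p=0$ & $7$ & $7$ & $6$ & $5^*$\\
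$g\geq 4,\ p=0$ & $4g-5$ & $4g-5$ & $4g-6$ & $4g-7$
\end{tabular}
\end{center}

By Harer \cite{Har}, in positive genus $\vcd\Mod(\Sigma)$ is $4g+p-4$ for $p>0$ and $4g-5$ for $p=0$. So Hamenst\"adt's bound does hold for the capacity dimension of $\EL$ on every punctured surface. On the other hand, her bound is not sharp if $g\geq 3$, or if $g=2$ and $p>0$. In the latter case the asymptotic dimension of the curve complex is strictly less than $\vcd\Mod(\Sigma)$.

It is natural to ask whether $\capdim\EL=3g+p-4$ for every surface, and we do not settle this. The capacity dimension remains undetermined for $g\geq 3$ and the covering dimension for $g\geq 4$. For closed surfaces of genus at least three, only the upper bound on the covering dimension is improved.

The covers in \cite{Ga} and \cite{BB} come from train tracks, and their multiplicity counts the possible dimensions of a large track. Our savings come from trees. There are three steps.
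\begin{itemize}
\item (Theorem \ref{puncture}) Adding a puncture raises $\capdim\EL$ by at most one. The fiber of the forgetful map on Teichm\"uller space is a plane, but in the metric of the curve complex it is one dimensional. Note that the first puncture raises the virtual cohomological dimension by two.
\item (Proposition \ref{free}) On a closed surface of genus at least three, the homology of the curve complex is generated by images of the dualizing modules of free groups, each of which fixes a curve. These groups push a hole around a planar surface whose double is $\Sigma$. This is the main new geometric input.
\item (Theorem \ref{covering}) As a result, the top cohomology of the mapping class group vanishes with coefficients that are controlled over $\C(\Sigma)$, and this vanishing bounds $\dim\EL$.
\end{itemize}
The first step rests on the description of the fibers by Kent, Leininger and Schleimer \cite{KLS} and, as in \cite{BBR}, on the Hurewicz theorem of Bell and Dranishnikov \cite{BD}. The second starts from Broaddus' generator for the homology of the curve complex \cite{Br}. The idea of reading the dimension of a boundary from cohomology is due to Bestvina and Mess \cite{BM}; see also Dranishnikov \cite{Dr}. Since $\C(\Sigma)$ is not proper, we prove the version that we need. The lower bound is a short consequence of Gabai's connectivity theorem. Lower estimates are also discussed in \cite{Ga}, and we claim no priority for this part.

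{\bf Plan of the paper.} Section 2 concerns hyperbolic graphs in general and gives criteria for lowering the dimension of the boundary. In Section 3 we study the effect of adding a puncture. Section 4 contains the relation in the homology of the curve complex, and in Section 5 we use it to bound the covering dimension. In Section 6 we prove the lower bound and assemble the Main Theorem. The appendix proves Broaddus' theorem in the form in which we use it.

\section{Boundaries of hyperbolic graphs}

\subsection{Dimensions and visual metrics}

A metric space has $\asdim\leq m$ if for each $R$ it has a uniformly bounded cover such that no $R$-ball meets more than $m+1$ members. It has $\capdim\leq m$ if there is $C$ such that for each small $s>0$ it has a cover by sets of diameter at most $Cs$ such that no $s$-ball meets more than $m+1$ members. For bounded spaces this is the Nagata dimension of \cite{LS}. The capacity dimension of a Gromov boundary does not depend on the visual metric \cite{Bu}.

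Let $X$ be a connected hyperbolic graph, not necessarily locally finite, with base vertex $o$. Give $Z=\partial X$ a visual metric $\varrho$ with parameter $a>1$. Thus $\langle\lambda,\mu\rangle=-\log_a\varrho(\lambda,\mu)$ is within a bounded amount of the Gromov product $(\lambda|\mu)$. For each $\lambda\in Z$ choose a $(1,c_0)$-quasi-geodesic ray $r_\lambda$ of vertices from $o$ to $\lambda$, with $c_0$ uniform. By thinness of triangles there is a constant $c$ with
\begin{equation}\label{rays}
\Big|\,d\big(r_\lambda(s),r_\mu(u)\big)-\big(s+u-2\min\{s,u,\langle\lambda,\mu\rangle\}\big)\Big|\leq c.
\end{equation}
Let $\widehat X$ be the set $Z\times[0,\infty)$ with the pseudometric pulled back by $(\lambda,s)\mapsto r_\lambda(s)$.

\subsection{Filling operators}

For a set $Y$, let $C_*(Y)$ be the oriented integral chain complex of the full simplex on $Y$, with the $\ell^1$-norm. A map of sets induces a chain map, which kills a simplex when it identifies two of its vertices. After ordering $Y$, two maps $\phi,\psi$ defined on $Y$ have a \emph{prism operator} $P$. It satisfies $\partial P+P\partial=\psi-\phi$, and $P(e)$ is a sum of at most $\dim e+1$ simplices with vertices in $\phi(e)\cup\psi(e)$.

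\begin{definition}
A pseudometric space $Y$ has \emph{property $F_k$} if for every $R$ there are a constant $D$ and a homomorphism $h\colon C_{k-1}(Y)\to C_k(Y)$ such that
\begin{enumerate}[(F1)]
\item $h(e)$ is supported in the $D$-neighborhood of $e$, for every $(k-1)$-simplex $e$ of diameter at most $R$;
\item $\partial h\partial\sigma=\partial\sigma$ for every $k$-simplex $\sigma$ of diameter at most $R$.
\end{enumerate}
It has \emph{property $F^b_k$} if we can also arrange that $\|h(e)\|\leq D$ in (F1). For a graph, these terms refer to the vertex set.
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}[(a)]
\item If $\asdim X<k$ then $X$ has $F_k^b$.
\item If $X$ has $F_k$ or $F_k^b$, then so does $\widehat X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a uniformly bounded cover such that each $R$-ball meets at most $k$ members, and mark a vertex in each member. Let $\phi$ send each vertex to the marked vertex of a member containing it. Then $\phi$ kills the $k$-simplices of diameter at most $R$, and hence their boundaries. Take $h$ to be the prism operator from $\phi$ to the identity.

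(b) Let $f\colon\widehat X\to X$ be the defining map, and let $h,D$ be given for $X$ and $R$. Choose a map $\psi$ from the $D$-neighborhood of $f(\widehat X)$ to $\widehat X$ such that $f\psi$ moves points by at most $D$. On simplices of diameter at most $R$ use $\psi hf+P$, where $P$ is the prism operator from $\psi f$ to the identity.
\end{proof}

\subsection{Passing to the boundary}

A filling operator on $X$ gives one on $Z$, in one degree lower.

\begin{lemma}\label{descent}
Suppose $X$ has $F_{k+1}$. There is $\epsilon\in(0,\frac1{10}]$ such that for every $1$-Lipschitz function $\rho\colon Z\to(0,1]$ there is a homomorphism $h_Z\colon C_{k-1}(Z)\to C_k(Z)$ with the following properties. For $\lambda\in Z$ and simplices $e,\sigma$ of dimensions $k-1,k$ contained in $B(\lambda,\epsilon\rho(\lambda))$,
\begin{enumerate}[(i)]
\item $h_Z(e)$ is supported in $B(\lambda,\rho(\lambda)/2)$;
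\item $\partial h_Z\partial\sigma=\partial\sigma$.
\end{enumerate}
If $X$ has $F^b_{k+1}$, then $\|h_Z(e)\|$ is bounded independently of $\rho$, $\lambda$ and $e$.
\end{lemma}

\begin{proof}
Put $b=\log_a2$ and $R=2+4b+c$. Let $h,D$ be given by property $F_{k+1}$ of $\widehat X$ for this $R$. Choose an integer $L>D+c+2b$ and a number $N$ with $a^{D+c+b-N}\leq\frac1{10}$. Set
$$\epsilon=a^{-N-2L},\qquad t(\lambda)=N-\log_a\rho(\lambda).$$
Note that $|t(\mu)-t(\lambda)|\leq b$ for $\mu\in B(\lambda,\rho(\lambda)/2)$. The \emph{height} of $(\nu,u)\in\widehat X$ is $u-t(\nu)$. For $0\leq j\leq 2L$ define $i_j\colon Z\to\widehat X$ by $i_j(\mu)=(\mu,t(\mu)+j)$. Let $P$ be the sum of the prism operators from $i_j$ to $i_{j+1}$, so that $\partial P+P\partial=i_{2L}-i_0$.

Fix $\lambda$ and write $B=B(\lambda,\epsilon\rho(\lambda))$. For $\mu,\mu'\in B$ we have $\langle\mu,\mu'\rangle\geq t(\lambda)+2L-b$. By \eqref{rays}, $P$ and the $i_j$ take simplices in $B$ to sums of simplices of diameter at most $R$.

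Suppose that $(\nu,u)$ is within $D$ of $i_j(\mu)$, where $\mu\in B$. Then \eqref{rays} gives
$$|u-t(\mu)-j|\leq D+c,\qquad \langle\mu,\nu\rangle\geq t(\mu)-D-c.$$
The second inequality implies $\varrho(\mu,\nu)\leq\rho(\lambda)/10$. Hence
\begin{equation}\label{height}
\nu\in B(\lambda,\rho(\lambda)/2),\quad\text{and the height of $(\nu,u)$ differs from $j$ by less than $L$.}
\end{equation}

Let $T=\mathrm{id}-\partial h$, acting on $C_k(\widehat X)$. Then $\partial T=\partial$, and $T$ kills the boundary of every $(k+1)$-simplex of diameter at most $R$. Let $\chi$ be the projection of $C_k(\widehat X)$ that retains the simplices all of whose vertices have height at least $L$. Let $\zeta\colon\widehat X\to Z$ be the first coordinate. Define
$$h_Z=\zeta\chi TP.$$
Property (i) follows from \eqref{height}. For a $k$-simplex $\sigma$ in $B$ we have $T\partial P\sigma=0$, and so
$$TP\partial\sigma=Ti_{2L}\sigma-Ti_0\sigma.$$
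By \eqref{height}, $\chi$ fixes the first term and kills the second. Therefore
$$\partial h_Z\partial\sigma=\zeta\partial Ti_{2L}\sigma=\zeta i_{2L}\partial\sigma=\partial\sigma.$$
In the bounded case $\|h_Z(e)\|\leq 2Lk(1+(k+2)D)$.
\end{proof}

\begin{prop}\label{lower dimension}
Let $k\geq 3$.
\begin{enumerate}[(a)]
\item If $X$ has $F_{k+1}$ and $\dim Z\leq k$, then $\dim Z\leq k-1$.
\item If $\asdim X\leq k$, then $\capdim Z\leq k-1$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\mathcal U$ be an open cover of $Z$ and put
$$\rho(\lambda)=\tfrac12\min\Big\{1,\ \sup_{U\in\mathcal U}\varrho(\lambda,Z-U)\Big\}.$$
Each ball $B(\lambda,\rho(\lambda))$ lies in a member of $\mathcal U$. Let $h_Z$ be given by Lemma \ref{descent}. Choose a locally finite open cover $\mathcal V$ of multiplicity at most $k+1$ that refines the cover by the balls $B(\mu,\epsilon\rho(\mu)/4)$. Every member of $\mathcal V$ containing $\lambda$ then lies in $B(\lambda,\epsilon\rho(\lambda))$. Let $K$ be the nerve of $\mathcal V$, and let $\kappa\colon Z\to K$ be given by a partition of unity.

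Mark a point in each member of $\mathcal V$. This defines a simplicial map $\tau\mapsto\bar\tau$ from $K$ to the full simplex on $Z$. For a simplex $\tau$ of $K$, let $S(\tau)\subset Z$ consist of the marked points of its vertices, together with the vertices of $h_Z(\bar e)$ for all $(k-1)$-faces $e$ of $\tau$. Let $E(\tau)$ be the $(k-1)$-skeleton of the simplex on $S(\tau)$. It is $(k-2)$-connected. Since $k\geq 3$, the Hurewicz theorem identifies $\pi_{k-1}E(\tau)$ with the group of $(k-1)$-cycles of $E(\tau)$.

We define a map $\Phi$ on $K$ with $\Phi(\tau)\subset E(\tau)$ for all $\tau$. On the $(k-2)$-skeleton it is the simplicial map. On a $(k-1)$-simplex $e$ we alter the simplicial map by an element of $\pi_{k-1}E(e)$, so that it represents the chain $\bar e-\partial h_Z\bar e$. The boundary of a $k$-simplex $\sigma$ then represents $\partial\bar\sigma-\partial h_Z\partial\bar\sigma=0$. Hence $\Phi$ extends over $\sigma$ with values in $E(\sigma)$.

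For $x\in Z$ let $f_x(\lambda)$ be the barycentric coordinate of $\Phi\kappa(\lambda)$ at the vertex $x$. The sets $W_x=\{f_x>0\}$ form an open cover of multiplicity at most $k$. If $\lambda\in W_x$ then $\varrho(\lambda,x)<\rho(\lambda)/2$, and so $\rho(\lambda)\leq2\rho(x)$. Thus $W_x\subset B(x,\rho(x))$, and this cover refines $\mathcal U$.

(b) By Lemma \ref{basic}, $X$ has $F^b_{k+1}$. We repeat the construction with $\rho$ equal to a small constant $s$. All constants below are independent of $s$.

Fix a uniformly bounded cover of $X$ such that each $c$-ball meets at most $k+1$ members, and pull it back by $\lambda\mapsto r_\lambda(u)$. By \eqref{rays}, the resulting sets have diameter at most a constant times $a^{-u}$, and each $a^{-u}$-ball meets at most $k+1$ of them. Let $\mathcal V$ consist of their open $a^{-u}/2$-neighborhoods, where $a^{-u}$ is a fixed small multiple of $s$. Then $\mathcal V$ is locally finite, has multiplicity at most $k+1$ and mesh less than $\epsilon s$, and has Lebesgue number comparable to $s$. Define $\kappa$ by normalizing the functions $\varrho(\,\cdot\,,Z-V)$. It is $C_1/s$-Lipschitz for the $\ell^1$-metric on $K$.

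The norms $\|h_Z(\bar e)\|$ are bounded. So, up to relabeling vertices, only finitely many problems occur in the definition of $\Phi$ on $(k-1)$-simplices. Fix a piecewise linear solution to each. Only finitely many extension problems then occur on $k$-simplices, and we again fix piecewise linear solutions. Now $\Phi$ is uniformly Lipschitz on simplices. It is therefore uniformly Lipschitz on $K$, because two points at $\ell^1$-distance $\eta<1$ are within $2\eta$ of a point in the common face of their carriers.

Thus every $f_x$ is $C_2/s$-Lipschitz. The sets $\{f_x\geq1/k\}$ cover $Z$ and have diameter at most $2s$. If a ball of radius $s/(2kC_2)$ meets $\{f_x\geq1/k\}$, then its center lies in $W_x$. This happens for at most $k$ values of $x$.
\end{proof}

\subsection{Coning off}

A Lipschitz map of hyperbolic graphs is \emph{alignment preserving} if the image of each geodesic segment is at uniformly bounded Hausdorff distance from a geodesic with the same endpoints.

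\begin{lemma}\label{coning}
If $f\colon X\to Y$ is alignment preserving and coarsely onto, then $\capdim\partial Y\leq\capdim\partial X$.
\end{lemma}

\begin{proof}
By Dowdall and Taylor \cite[Theorem 3.2]{DT}, $f$ identifies $\partial Y$ with the set of $\lambda\in\partial X$ for which $f(r_\lambda)$ is unbounded. Base $Y$ at $f(o)$. For $\lambda\in\partial Y$ put $\ell_\lambda(u)=\sup_{s\leq u}d(f(o),f(r_\lambda(s)))$. These functions are nondecreasing, unbounded and uniformly coarsely Lipschitz. Since $f$ takes the center of a triangle close to the center of the image triangle,
\begin{equation}\label{products}
(\lambda|\mu)_Y=\ell_\lambda\big((\lambda|\mu)_X\big)+O(1).
\end{equation}

Suppose $m=\capdim\partial X$ is finite. Lang and Schlichenmaier \cite[Proposition 4.1]{LS} provide $r>1$, a constant $C$, and covers $\mathcal B^j$ of $\partial X$ for $j\geq0$, colored with $m+1$ colors, such that:
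\begin{itemize}
\item the members of $\mathcal B^j$ have diameter at most $Cr^{-j}$, and each $r^{-j}$-ball lies in one of them;
\item if $U\in\mathcal B^j$ and $U'\in\mathcal B^{j'}$ have the same color and $j\geq j'$, then either $U\cap U'=\emptyset$ or $U\subset U'$.
\end{itemize}
Let $n$ be large. For $\lambda\in\partial Y$ take the least $j$ with $\ell_\lambda(j\log_ar)\geq n$, and select $U_\lambda\in\mathcal B^j$ containing the $r^{-j}$-ball about $\lambda$. Minimality of $j$ gives $\ell_\lambda(j\log_ar)=n+O(1)$. By \eqref{products} there is a constant $C'$ with
$$\{\mu:(\lambda|\mu)_Y\geq n+C'\}\ \subset\ U_\lambda\cap\partial Y\ \subset\ \{\mu:(\lambda|\mu)_Y\geq n-C'\}.$$
Discard each selected set that lies in a selected set with the same color and smaller $j$. Every selected set lies in one that remains, and the remaining sets of a given color are disjoint. So we have covers of $\partial Y$ of multiplicity at most $m+1$, at all small scales, whose mesh and Lebesgue number are comparable. Let $s$ be half the Lebesgue number and replace each member by the set of points whose $s$-ball it contains. The result is a cover as in the definition of $\capdim\partial Y\leq m$.
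\end{proof}

\section{Adding a puncture}

In this section $\Sigma'=\Sigma-\{z\}$.

\begin{thm}\label{puncture}
$\capdim\EL(\Sigma')\leq\capdim\EL(\Sigma)+1$.
\end{thm}

\subsection{Notation and background}\label{trees}

A curve in $\Sigma'$ is \emph{surviving} if it remains essential and nonperipheral in $\Sigma$. Let $\C^s$ be the subgraph of $\C(\Sigma')$ spanned by the surviving curves, with its own path metric $d$. Forgetting $z$ defines a $1$-Lipschitz map $\Pi\colon\C^s\to\C(\Sigma)$. If $\Sigma$ is closed then every curve survives.

The graph $\C^s$ is connected and hyperbolic, by G\"ultepe, Leininger and Pho-on \cite{GLP}. Every curve in $\Sigma'$ is disjoint from a surviving curve. So the inclusion $\C^s\to\C(\Sigma')$ is coarsely onto, and $\C^s$ is a twist-free multicurve graph in the sense of Vokes. By \cite[Theorem 1.1]{Vo} it is hierarchically hyperbolic with respect to subsurface projections to its witnesses, one of which is $\Sigma'$. Hence any two vertices are joined by a uniform quasi-geodesic that is also a uniform unparametrized quasi-geodesic in $\C(\Sigma')$ \cite[Theorem 4.4]{BHS}. By the Morse lemma in $\C^s$, the inclusion is alignment preserving.

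The fibers of $\Pi$ are described in \cite[Section 7]{KLS}; see also \cite{LMS,GLP}. Fix a complete hyperbolic metric of finite area on $\Sigma$. For a curve $c$ in $\Sigma$, the fiber $T_c=\Pi^{-1}(c)$ is $\pi_1(\Sigma)$-equivariantly isomorphic to the tree dual to the lifts of the geodesic $c$ in $\mathbb H^2$. Here $\pi_1(\Sigma)$ acts on the fiber by point pushing. Thus a vertex $x$ of $\C^s$ is specified by the curve $\Pi(x)$ and the closure $U_x\subset\mathbb H^2$ of a component of the complement of its lifts. This component records the position of $z$. The same description applies to pairs of disjoint curves, and gives:
\begin{quote}
$d(x,y)\leq1$ if and only if $\Pi(x)$ and $\Pi(y)$ are equal or adjacent and $U_x\cap U_y\neq\emptyset$.
\end{quote}

\subsection{The dimension of the fibers}

\begin{lemma}\label{fibers}
$\asdim\C^s\leq\asdim\C(\Sigma)+1$.
\end{lemma}

\begin{proof}
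Fix a curve $c$ in $\Sigma$ and an integer $r\geq1$. Call a vertex $u$ of $\C^s$ \emph{near} if $\Pi(u)$ is within $r$ of $c$. We claim that
\begin{equation}\label{lift}
\text{if $u$ is near, $x\in T_c$ and $U_u\cap U_x\neq\emptyset$, then $d(u,x)\leq r$.}
\end{equation}
This is clear if $\Pi(u)=c$. Otherwise take a point of $U_u\cap U_x$, and lift a geodesic from $\Pi(u)$ to $c$ using regions that contain this point.

Let $G_r$ be the graph on the vertices of $T_c$ in which $x$ and $y$ are joined whenever $U_x$ and $U_y$ both meet $U_u$ for some near $u$. It contains $T_c$ and has three further properties.
\begin{enumerate}[(1)]
\item If $x,y$ are adjacent in $G_r$ then $d(x,y)\leq2r$. This follows from \eqref{lift}.
\item If $x,y\in T_c$ and $d(x,y)\leq r$, then their distance in $G_r$ is at most $r+1$. To see this, take a geodesic $x=u_0,\dots,u_l=y$ in $\C^s$. All its vertices are near. Choose $w_i\in T_c$ whose region meets $U_{u_{i-1}}\cap U_{u_i}$. Then consecutive terms of $x,w_1,\dots,w_l,y$ are equal or adjacent in $G_r$.
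\item If $x,y$ are adjacent in $G_r$, then every vertex of the segment $[x,y]\subset T_c$ is within $1$ of $x$ in $G_r$. Indeed, a connected set that meets $U_x$ and $U_y$ meets all the regions between them.
\end{enumerate}
By (3), for any $x$ and $y$ the segment $[x,y]\subset T_c$ lies in the $1$-neighborhood of every path in $G_r$ from $x$ to $y$. By Manning's bottleneck criterion \cite{Ma}, $G_r$ is quasi-isometric to a tree with universal constants. So its vertices are covered by two families of sets, with diameters bounded in terms of $r$, such that distinct sets in one family are more than $r+1$ apart. In the metric $d$, these sets still have diameters bounded in terms of $r$, by (1). Distinct sets in one family are more than $r$ apart, by (2). Hence the fibers $(T_c,d)$ have $\asdim\leq1$ uniformly in $c$.

By \eqref{lift}, the preimage of the $r$-ball about $c$ lies in the $r$-neighborhood of $T_c$. So for each $r$ these preimages also have $\asdim\leq1$ uniformly. The theorem of Bell and Dranishnikov \cite{BD} says that if a Lipschitz map from a geodesic space has this property, then the asymptotic dimension of the domain exceeds that of the target by at most $1$.
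\end{proof}

\begin{proof}[Proof of Theorem \ref{puncture}]
Let $m=\capdim\EL(\Sigma)$. It is finite by \cite{BB}, and $m\geq1$ since $\EL(\Sigma)$ is connected \cite{Ga}. Buyalo's inequality and Lemma \ref{fibers} give $\asdim\C^s\leq m+2$. Then $\capdim\partial\C^s\leq m+1$ by Proposition \ref{lower dimension}(b). Now apply Lemma \ref{coning} to the inclusion $\C^s\to\C(\Sigma')$.
\end{proof}

\section{The Steinberg module}

In this section $\Sigma$ is closed of genus $g\geq3$, and $\Gamma<\Mod(\Sigma)$ is a torsion-free subgroup of finite index. By Harer \cite{Har}, $\Gamma$ has a finite classifying space and is a duality group of dimension $4g-5$. Its dualizing module is the \emph{Steinberg module} $\St=\widetilde H_{2g-2}(\C(\Sigma);\Z)$. In particular, for every $\Gamma$-module $N$,
\begin{equation}\label{duality}
H^{4g-5}(\Gamma;N)\cong(\St\otimes N)_\Gamma.
\end{equation}

\subsection{Symbols}\label{symbols}

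A finite set of curves is \emph{nonfilling} if some curve has intersection number zero with each of its members. For example, a set of curves that can be drawn with disconnected union is nonfilling. The nonfilling sets are the simplices of a complex $\mathcal N$.

For a simplex $s$ of $\mathcal N$, let $D(s)\subset\C(\Sigma)$ be the subcomplex spanned by the curves that have intersection number zero with $s$. It is a cone, with apex any boundary curve of the subsurface filled by $s$. So there is a map $\mathcal N\to\C(\Sigma)$, unique up to homotopy, that takes each simplex $s_0\subset\dots\subset s_j$ of the barycentric subdivision into $D(s_0)$. By uniqueness it is $\Mod(\Sigma)$-equivariant on homology.

Let $c_1,\dots,c_{2g}$ be curves, any $2g-1$ of which are nonfilling. The boundary of the simplex that they span is a cycle in $\mathcal N$. Its image in $\St$ is the \emph{symbol} $[c_1,\dots,c_{2g}]$. Symbols are alternating and equivariant, and they satisfy:
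\begin{enumerate}[(S1)]
\item The symbol of a nonfilling set is zero.
\item If any $2g-1$ of $c_0,\dots,c_{2g}$ are nonfilling, then $\sum_i(-1)^i[c_0,\dots,\widehat{c_i},\dots,c_{2g}]=0$.
\end{enumerate}
A \emph{chain} is a sequence of $2g$ curves in which consecutive curves meet once and all other pairs are disjoint. The mapping class group acts transitively on chains \cite[Section 1.3]{FM}.

\begin{thm}[Broaddus \cite{Br}]\label{broaddus}
The symbol of a chain generates $\St$ as a $\Mod(\Sigma)$-module.
\end{thm}

Broaddus works with arc systems. A proof in terms of symbols is given in the appendix.

\subsection{Pushing a hole}

Write $\Sigma$ as the double of a compact planar surface $F$ with $g+1$ boundary components $\gamma_0,\dots,\gamma_{g-1},z$. An arc in $F$ that joins two different boundary components doubles to a curve in $\Sigma$, which we denote by the same letter. Let $F_0$ be obtained from $F$ by capping off $z$ with a disk. Choose disjoint arcs $a_0,\dots,a_{g-1}$ in $F_0$, where $a_i$ joins $\gamma_i$ to $\gamma_{i+1}$ and $\gamma_g=\gamma_0$. They cut $F_0$ into two polygons. Let $\mathcal T$ be the $g$-valent tree dual to their lifts in the universal cover $\widetilde F_0$.

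We think of $z$ as the boundary of a small hole that moves in $F_0$. By dragging the hole, each interior point of $\widetilde F_0$ identifies $F$, up to isotopy, with the complement of a small disk about the image of that point. Since $g\geq3$, we have $\chi(F_0)<0$. So dragging around loops embeds $\pi_1(F_0)$ in the mapping class group of $F$, where isotopies may rotate the boundary \cite[Section 4.2]{FM}. Doubling embeds it in $\Mod(\Sigma)$, since cutting along $\partial F$ recovers the original mapping class. Call the image $H$. It is a free group of rank $g-1$ that fixes the oriented nonseparating curve $\gamma_0$, and it acts freely and cocompactly on $\mathcal T$.

Let $e$ be an edge of $\mathcal T$, and place the hole on the corresponding lift of an arc $a_i$. The hole cuts $a_i$ in two. We get $g+1$ arcs in $F$, which form a cycle through all the boundary components. Go around this cycle, leaving $\gamma_0$ along $a_0$, and list the arcs and boundary components in order. Omit $\gamma_0$ and the last arc. What remains is a chain, whose symbol we call $x_e$. By construction $x_{he}=hx_e$ for $h\in H$.

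\begin{lemma}\label{relation}
For each vertex $v$ of $\mathcal T$ there are signs such that $\sum_{e\ni v}\pm x_e=0$.
\end{lemma}

\begin{proof}
Place the hole inside the polygon corresponding to $v$. In this polygon choose disjoint arcs $b_0,\dots,b_{g-1}$, with $b_i$ joining $z$ to $\gamma_i$. Put
$$O=\{\gamma_1,\dots,\gamma_{g-1},z\},\qquad A=\{a_0,\dots,a_{g-2}\}.$$
For $0\leq i\leq g-2$ consider the set $R_i=O\cup A\cup\{b_i,b_{i+1}\}$ of $2g+1$ curves. Two kinds of subsets of $R_i$ are nonfilling.
\begin{enumerate}[(a)]
\item \emph{Those whose arcs do not connect all $g+1$ boundary components of $F$.} In this case some simple closed curve in the interior of $F$ misses the arcs and separates the boundary components into two nonempty sets. It is essential in $\Sigma$.
\item \emph{Those that omit some $\gamma\in O$.} The $g+1$ arcs of $R_i$ cut $F$ into two disks. One is a hexagon with sides $a_i,b_i,b_{i+1}$. The other has a side on every component of $\partial F$, so it contains an arc from $\gamma$ to $\gamma_0$. The double of this arc misses $R_i-\{\gamma\}$.
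\end{enumerate}
Removing an arc other than $a_i,b_i,b_{i+1}$, or removing any two arcs, leaves a subset of type (a). Hence (S2) applies to $R_i$, and by (S1) all but three of its terms vanish. Writing
$$S_j=[O,A,b_j],\qquad T_i=[O,\,A-\{a_i\},\,b_i,b_{i+1}],$$
we obtain $S_{i+1}=\pm S_i\pm T_i$. Also $S_0=0$, because $z\cup b_0$ is disjoint from the other curves in this symbol. Therefore
$$S_{g-1}=\pm T_0\pm\dots\pm T_{g-2}.$$

Now slide the hole onto the side $a_i$ of the polygon. The arcs $b_i$ and $b_{i+1}$ become the two halves of $a_i$. Thus for $i\leq g-2$ we have $T_i=\pm x_e$, where $e$ is the edge at $v$ dual to $a_i$. In the same way $S_{g-1}=\pm x_e$ for the edge dual to $a_{g-1}$.
\end{proof}

\begin{prop}\label{free}
There are finitely generated free subgroups $H_1,\dots,H_l$ of $\Gamma$, each fixing an oriented nonseparating curve, such that for every $\Gamma$-module $N$ there is a surjection
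$$\bigoplus_{j=1}^lH^1(H_j;N)\longrightarrow H^{4g-5}(\Gamma;N).$$
\end{prop}

\begin{proof}
Since $H$ acts freely on $\mathcal T$, the signs $\varepsilon(v,e)$ in Lemma \ref{relation} can be chosen $H$-invariantly. Since $\mathcal T$ is a tree, there are signs $\eta(v)$ such that $\eta(v)\varepsilon(v,e)$ takes opposite values at the two ends of every edge $e$. They are unique up to a global sign, so a subgroup $H'<H$ of index at most two preserves them. Orient each edge toward the end where this value is $+1$. The relations of Lemma \ref{relation} now say that $e\mapsto x_e$ vanishes on coboundaries. We obtain an $H'$-map
$$H^1_c(\mathcal T;\Z)\longrightarrow\St$$
whose image $Q$ contains the symbol of a chain.

Write $\Mod(\Sigma)=\bigsqcup_j\Gamma\phi_j$ and put $H_j=\Gamma\cap\phi_jH'\phi_j^{-1}$. By Theorem \ref{broaddus}, the subgroups $\phi_jQ$ generate $\St$ over $\Gamma$. The group $H_j$ acts freely and cocompactly on a copy of $\mathcal T$, so its dualizing module is $D_j=H^1_c(\mathcal T;\Z)$. We therefore have a surjection
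$$\bigoplus_j\Z\Gamma\otimes_{\Z H_j}D_j\longrightarrow\St.$$
Tensor with $N$ and take coinvariants. Since $(D_j\otimes N)_{H_j}\cong H^1(H_j;N)$, the claim follows from \eqref{duality}.
\end{proof}

\section{Cohomology with control in the curve complex}

Now let $\Sigma=\Sigma_{g,p}$ with $g\geq3$ and $p\geq0$, and write $X$ for its curve graph. We keep the subgroup $\Gamma<\Mod(\Sigma_{g,0})$. For $0\leq i\leq p$ let $G_i$ be its preimage in the pure mapping class group of $\Sigma_{g,i}$, and put $G=G_p$. The Birman exact sequences
$$1\to\pi_1(\Sigma_{g,i})\to G_{i+1}\to G_i\to1$$
show that $G$ has a finite classifying space. For the facts about group cohomology used below, see \cite{Bro}.

\subsection{The coefficient module}

Fix $k\geq2$ and a vertex $o$ of $X$. Let $A\subset C_{k-1}(X)$ be the group of $(k-1)$-cycles in the full simplex on the vertices of $X$. Let $M$ be the group of functions $f\colon G\to A$ for which there is a constant $D$ such that $f(\phi)$ is supported in $B(\phi o,D)$ for all $\phi\in G$. It is a $G$-module under $(\psi f)(\phi)=f(\phi\psi)$, and it does not depend on $o$.

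\begin{lemma}\label{reducible}
Let $\Lambda<G_i$ be a subgroup of type $FP_\infty$ that fixes an oriented nonseparating curve $c$ in $\Sigma_{g,i}$. Let $\widetilde\Lambda$ be its preimage in $G$. Then $H^q(\widetilde\Lambda;M)=0$ for $q>p-i$.
\end{lemma}

\begin{proof}
We use downward induction on $i$. Let $i=p$. Let $M_D$ consist of those $f$ for which every $f(\phi)$ is supported in $B(\phi c,D)$. This ball depends only on the coset $\phi\Lambda$. So $M_D$ is a $\Lambda$-submodule, and it is a product, over the cosets, of modules coinduced from the trivial group. Its higher cohomology vanishes. Now $M$ is the increasing union of the $M_D$, and the cohomology of a group of type $FP_\infty$ commutes with direct limits.

Let $i<p$, and let $\Lambda'$ be the preimage of $\Lambda$ in $G_{i+1}$. It acts on the tree $T_c\subset\C(\Sigma_{g,i+1})$ of Section \ref{trees}. There are no inversions, because the two sides of $c$ are preserved. Since $c$ is nonseparating, $\pi_1(\Sigma_{g,i})$ is transitive on vertices and on edges, and its stabilizers are finitely generated free groups. So each vertex or edge stabilizer in $\Lambda'$ surjects onto $\Lambda$ with finitely generated free kernel, and hence is of type $FP_\infty$. It also fixes an oriented nonseparating curve in $\Sigma_{g,i+1}$. By induction, the vertex and edge stabilizers in $\widetilde\Lambda$ have no cohomology with coefficients in $M$ above degree $p-i-1$. The Mayer--Vietoris sequence for the action of $\widetilde\Lambda$ on $T_c$ completes the proof.
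\end{proof}

\begin{prop}\label{vanishing}
$H^q(G;M)=0$ for $q\geq4g+p-5$.
\end{prop}

\begin{proof}
Let $B$ be the kernel of $G\to\Gamma$. Lemma \ref{reducible}, with $i=0$ and $\Lambda$ trivial, gives $H^q(B;M)=0$ for $q>p$. Put $N=H^p(B;M)$. By the Hochschild--Serre spectral sequence, $H^q(G;M)=0$ for $q>4g+p-5$, and
$$H^{4g+p-5}(G;M)\cong H^{4g-5}(\Gamma;N).$$
For the free groups $H_j$ of Proposition \ref{free}, the same spectral sequence gives $H^1(H_j;N)\cong H^{p+1}(\widetilde H_j;M)$. This group vanishes by Lemma \ref{reducible}. So $H^{4g-5}(\Gamma;N)=0$ by Proposition \ref{free}.
\end{proof}

\subsection{From cohomology to filling}

Let $E$ be a contractible simplicial complex on which $G$ acts freely and cocompactly, and let $E_*$ be its simplicial chain complex. Choose an equivariant map $\alpha$ from the vertices of $E$ to the vertices of $X$. It induces a chain map $\alpha\colon E_*\to C_*(X)$. A chain in $E$ \emph{lies over} a subset of $X$ if $\alpha$ takes all its vertices into that subset.

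\begin{lemma}\label{acyclic}
For every $r$ there is $r'$ such that each reduced cycle in $E$ lying over a ball $B(x,r)$ bounds a chain lying over $B(x,r')$.
\end{lemma}

\begin{proof}
Durham, Minsky and Sisto \cite[Theorem B]{DMS} proved that the mapping class group has a bounded bicombing by uniform hierarchy paths. Transfer it to $E$ by a quasi-isometry, and fix a vertex $v_0$ of the cycle. For each vertex $v$ we get a sequence of vertices $\phi_t(v)$, $t=0,1,\dots$, which starts at $v_0$ and is eventually equal to $v$. It has the following properties, with uniform constants. The maps $\phi_t$ and $\phi_{t+1}$ are close in $E$. Each $\phi_t$ takes adjacent vertices to vertices that are close in $E$. Finally, $\alpha\phi_t(v)$ is close to a geodesic from $\alpha(v_0)$ to $\alpha(v)$.

Since $E$ is contractible and cocompact, cycles of bounded diameter in $E$ bound chains of bounded diameter. By induction on dimension, the $\phi_t$ extend to chain maps on the finite subcomplex supporting the cycle, and consecutive ones are chain homotopic. All these operators take a simplex to a chain uniformly near the images of its vertices. We may take the first chain map to be induced by the constant map and the last to be the inclusion. The sum of the homotopies gives the required chain.
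\end{proof}

\begin{thm}\label{covering}
If $g\geq3$, then $X$ has property $F_k$ for all $k\geq4g+p-5$, and $\dim\EL\leq4g+p-7$.
\end{thm}

\begin{proof}
We locate chains of $E$ in $X$ by means of $\alpha$. Call a homomorphism \emph{controlled} if it takes each simplex to a chain located within a uniform distance of that simplex in $X$. There are finitely many orbits of simplices in $E$. So evaluation at $1\in G$ identifies $\mathrm{Hom}_G(E_q,M)$ with the group of controlled homomorphisms $E_q\to A$. These need not be equivariant.

The homomorphism $\partial\alpha\colon E_k\to A$ is a controlled cocycle. By Proposition \ref{vanishing} there is a controlled homomorphism $w\colon E_{k-1}\to A$ with $w\partial=\partial\alpha$.

Fix $R$. Let $C_*^R\subset C_*(X)$ be spanned by the simplices of diameter at most $R$ and dimension at most $k$. The image of $\alpha$ is coarsely dense in $X$. So Lemma \ref{acyclic} and induction on dimension give a controlled chain map $\beta\colon C_*^R\to E_*$ that takes vertices to vertices. A reduced cycle in $C_*(X)$ bounds its cone from any vertex. Hence a second induction gives a controlled homomorphism $P$ on $C_*^R$ with $\partial P+P\partial=\mathrm{id}-\alpha\beta$.

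For a $(k-1)$-simplex $e$ of $C^R_*$, let $h_0(e)$ be the cone on the cycle $w\beta(e)$ from a vertex of $e$. Then $h=h_0+P$ is controlled. For a $k$-simplex $\sigma$ of $C_*^R$,
$$\partial h\partial\sigma=w\partial\beta\sigma+\partial P\partial\sigma=\alpha\beta\partial\sigma+(\partial\sigma-\alpha\beta\partial\sigma)=\partial\sigma.$$
Extending $h$ by zero proves $F_k$.

Finally, $m=\dim\EL$ is finite \cite{Ga}. If $m\geq4g+p-6$, then $m\geq3$ and $X$ has $F_{m+1}$. Proposition \ref{lower dimension}(a) would then give $\dim\EL\leq m-1$, a contradiction.
\end{proof}

\section{Dimension of $\EL$}

\subsection{The lower bound}

Put $n=3g+p-4$. Gabai \cite{Ga} proved that $\EL$ is $(n-1)$-connected.

\begin{prop}\label{lower bound}
The space $\EL$ contains a compact set of dimension at least $n$, and $\asdim\C(\Sigma)\geq n+1$.
\end{prop}

\begin{proof}
Write $\Sigma$ as the double of a sphere with $g+1$ holes from whose boundary $p$ points have been removed. Let $\iota$ be the reflection, and choose an invariant complete hyperbolic metric of finite area. The fixed set of $\iota$ consists of closed geodesics and geodesics running between cusps. It separates $\Sigma$ into two halves, which $\iota$ exchanges.

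We claim that $\iota$ acts freely on $\EL$. An invariant ending lamination is connected, so some leaf meets the fixed set. No leaf is closed or runs out a cusp, so this leaf is not contained in the fixed set. It cannot cross its mirror image, so it is perpendicular to the fixed set wherever they meet. By minimality they meet more than once. A segment of the leaf between two such points, together with its mirror image, is a closed leaf. This contradiction proves the claim.

Since $\EL$ is $(n-1)$-connected, we can build, one pair of hemispheres at a time, a map $S^n\to\EL$ that is equivariant for the antipodal map and $\iota$. Let $K$ be its image. If $\dim K<n$, then $\dim K/\iota<n$, and the double cover $K\to K/\iota$ is classified by a map to $\mathbb{RP}^{n-1}$. This gives an odd map $S^n\to S^{n-1}$, contradicting the Borsuk--Ulam theorem.

Since $K$ is compact, the union of the rays $r_\lambda$ for $\lambda\in K$ is quasi-isometric to a proper geodesic hyperbolic space with boundary $K$, namely its hyperbolic approximation \cite[Chapters 6 and 7]{BS}. Such a space has asymptotic dimension at least $\dim K+1$ \cite[Theorem 10.1.2]{BS}.
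\end{proof}

\subsection{Proof of the Main Theorem}

Proposition \ref{lower bound} gives $3g+p-4\leq\dim\EL\leq\capdim\EL$ in all cases.

For $g=0$ we have $\capdim\EL\leq p-4$ by \cite{BB}. The hyperelliptic involutions give isomorphisms $\C(\Sigma_{1,2})\cong\C(\Sigma_{0,5})$ and $\C(\Sigma_{2,0})\cong\C(\Sigma_{0,6})$; see \cite{Luo}. Hence $\capdim\EL(\Sigma_{1,2})\leq1$ and $\capdim\EL(\Sigma_{2,0})\leq2$. Repeated use of Theorem \ref{puncture} gives
$$\capdim\EL(\Sigma_{1,p})\leq p-1,\qquad\capdim\EL(\Sigma_{2,p})\leq p+2.$$
Both bounds equal $3g+p-4$.

For $g\geq3$ we start from the bound $\capdim\EL(\Sigma_{g,0})\leq4g-5$ of \cite{BB}, and Theorem \ref{puncture} gives $\capdim\EL(\Sigma_{g,p})\leq4g+p-5$. The upper bound on $\dim\EL$ is Theorem \ref{covering}. \qed

\begin{proof}[Proof of Corollary \ref{asdim}]
By Buyalo's inequality it suffices to show that $\asdim\C(\Sigma)\geq\capdim\EL+1$. For $g\leq2$ this follows from the Main Theorem and Proposition \ref{lower bound}. For $g\geq3$, Proposition \ref{lower bound} gives $\asdim\C(\Sigma)\geq3$, so Proposition \ref{lower dimension}(b) applies.
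\end{proof}

\begin{remark}
The operator $h$ of Theorem \ref{covering} has controlled supports, but our argument gives no bound on $\|h(e)\|$. This is why the bound $4g+p-7$ is obtained for the covering dimension only.
\end{remark}

\appendix
\section{Chains generate the Steinberg module}

We prove Theorem \ref{broaddus}. The argument is Broaddus' reduction \cite{Br}, rewritten for symbols.

Fix a point $*$ in the closed surface $\Sigma$. A \emph{loop system} is a finite collection of essential simple loops at $*$ that are disjoint elsewhere. Two loops \emph{cross} if their ends alternate around $*$. Fewer than $2g$ loops do not carry $H_1(\Sigma)$, and are nonfilling as a set of curves. So a system of $2g$ loops has a symbol, and a system of $2g+1$ loops satisfies (S2). Suppose that the graph recording the crossings is disconnected. Replacing the ends by straight chords in a disk about $*$ makes the union of the curves disconnected, so in this case the symbol is zero.

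The arc complex of $(\Sigma,*)$ is contractible. Its subcomplex $\mathcal A_\infty$, formed by the systems that do not cut $\Sigma$ into disks, contains the $(2g-2)$-skeleton. Passing to the essential boundary curves of regular neighborhoods, and then forgetting $*$, defines a homotopy equivalence $\mathcal A_\infty\to\C(\Sigma)$. These results are due to Harer; see \cite{Har} and \cite[Sections 2 and 3]{Br}. The equivalence is carried by the subcomplexes $D(s)$ of Section \ref{symbols}, so up to homotopy it factors through $\mathcal N$. Hence $\St$ is spanned by the symbols of systems of $2g$ loops.

A \emph{tail of length $m$} in such a system is a sequence of distinct loops $c_1,\dots,c_m$ such that, for $i<m$, the loop $c_i$ crosses no loop of the system other than its neighbors in the sequence. Any loop is a tail of length one. A system with a tail of length $2g$ and nonzero symbol is a chain. So it suffices to express the symbol of a system with a tail of length $m<2g$ in terms of systems with longer tails.

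We may assume that the symbol is nonzero. Then the loops cut $\Sigma$ into disks, and by Euler characteristic there is only one disk. Choose an end of $c_1$, and join the corners on its two sides by an arc in this disk. The result is a loop $c_0$ that crosses $c_1$ and no other loop. Apply (S2) to the enlarged system. Deleting $c_0$ returns the original system. Deleting $c_i$ with $1\leq i\leq m$ separates $c_0,\dots,c_{i-1}$ from the remaining loops in the crossing graph, so these terms vanish. Deleting any other loop leaves a system with the tail $c_0,c_1,\dots,c_m$. \qed

\end{document}
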